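\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\let\ve=\varepsilon
\let\ol=\overline
\newcommand{\thalf}{\tfrac12}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\bk}{\mathbf k}
\newcommand{\bm}{\mathbf m}
\newcommand{\by}{\mathbf y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
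\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Non-vanishing of $\GL(n)$ $L$-functions at the central point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge4$. Counting with harmonic weights, we show that $L(\frac12,\pi)\ne0$ for at least $\frac23-\ve$ of the Hecke--Maass cusp forms $\pi$ on $\GL(n)$ of any large prime conductor.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
In a natural family of automorphic representations that are not self-dual, almost every central value should be non-zero. Most of the unconditional evidence comes from mollified moments. For Dirichlet characters and for modular forms, see Iwaniec and Sarnak \cite{IS99,IS00} and Kowalski and Michel \cite{KM}. Much less is known in higher degree, where the trace formulas are harder to control.

We study this question for the standard $L$-functions of $G=\GL_n$ over $\Q$. Let $q$ be a prime, and let
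\[
\cF(q)=\{\pi\subset L^2_{\rm cusp}(G(\Q)\R_{>0}\backslash G(\A)):\ \pi\text{ has conductor }q,\ \pi_\infty\text{ is spherical}\}.
\]
These are the Hecke--Maass newforms for $\Gamma_1(q)$. We write $\mu=(\mu_1,\dots,\mu_n)$, with $\sum\mu_j=0$, for the archimedean parameter of $\pi$, and $\alpha_p=(\alpha_{p,1},\dots,\alpha_{p,n})$ for its Satake parameter at $p$. On $G(\R)$, the Whittaker function of the $L^2$-normalized newform is a constant multiple of Jacquet's function $W_\mu$. The \emph{harmonic weight} $\omega_\pi$ is the squared modulus of this constant. Up to local factors at $q$ and $\infty$, it is $1/L(1,\pi,\mathrm{Ad})$.

Let $M$ be a Dirichlet polynomial of length $q^\theta$ which imitates $1/L(\frac12,\pi)$. In a family of unitary type, the first two moments of $L(\frac12,\pi)M$, if they can be evaluated, lead to the non-vanishing proportion
\[
\frac{\theta}{1+\theta}.
\]
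For holomorphic forms on $\Gamma_1(q)$, Djankovi\'c \cite{Dj} reached $\theta<\frac12$ and the proportion $\frac13$. Zhou \cite{Zh} has recently reached $\theta<1$ and the proportion $\frac12$.

\subsection{The two-piece mollifier and degree three}
Michel and VanderKam \cite{MV} added to $M$ its complex conjugate, twisted by the root number. This amounts to replacing $L(\frac12,\pi)M$ by its real part, and the proportion becomes
\begin{equation}\label{eqMV}
\frac{2\theta}{1+2\theta}.
\end{equation}
The price is that the mean of $L(\frac12,\pi)^2M^2$ must be computed as well.

On $\GL(3)$, Huang, Liu and Xu \cite{HLX} obtained a positive harmonic proportion in the spectral aspect. Wang and Wang \cite{WW} then used the two-piece mollifier for prime level and trivial central character. They allow $\theta<\frac12$, which gives the harmonic proportion $\frac12-\ve$. Their theorem is the closest predecessor of ours.

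\subsection{Results of Blomer and Tsuzuki in higher degree}
For general $n$, Tsuzuki \cite{Ts} proved that there exist Hecke--Maass forms of large level with non-vanishing $L$-values. Blomer \cite[Theorem 4, Corollary 5]{Bl} proved a large sieve inequality for $\Gamma_0(q)$, valid for polynomials of length up to a small multiple of $q$, and deduced a second moment bound that is sharp up to $q^\ve$. In that range the Kuznetsov formula has no off-diagonal terms. Since $L(\frac12,\pi)$ has length $q^{1/2}$, the range corresponds to $\theta<\frac12$. Blomer also discovered \cite[Theorem 3]{Bl} that only one Weyl element has a non-zero Kloosterman sum with moduli $(q,\dots,q)$. We have not found a positive proportion in the literature for these families in any degree $n\ge4$.

\subsection{Our main results}
We show that \eqref{eqMV} holds for every $\theta<1$ and every $n\ge4$. For a finite set $S$ of primes, let $\cX$ be the space of parameters $(\mu,(\alpha_p)_{p\in S})$ of irreducible unitary spherical representations.

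\begin{theorem}\label{thm1}
Let $n\ge4$, and let $h\ge0$ be a continuous function of compact support on $\cX$ which is not identically zero on the tempered parameters. For every $\ve>0$ and every sufficiently large prime $q$,
\[
\sum_{\substack{\pi\in\cF(q)\\ L(\frac12,\pi)\ne0}}h(\pi)\,\omega_\pi\ \ge\ \Big(\frac23-\ve\Big)\sum_{\pi\in\cF(q)}h(\pi)\,\omega_\pi .
\]
\end{theorem}

The theorem is unconditional, and the proportion depends neither on $n$ nor on the local conditions imposed by $h$. We do not remove the harmonic weights.

When $\theta>\frac12$, Kloosterman sums to moduli $qc$, with $c$ arbitrary, contribute to the main term of the second moment. We avoid evaluating them. We prove instead that their contribution is unchanged if $q$ and the length of the $L$-function are dilated together while the mollifier stays fixed. At the new, much larger level, the functional equation tells us what the contribution is.

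To state this we need some notation. An \emph{index} is a tuple $\bk=(k_1,\dots,k_n)$ of positive integers with $k_{j+1}\mid k_j$, and we put $|\bk|=k_1\cdots k_n$. Let $s_\bk$ be the product over $p$ of the Schur polynomials in $\alpha_p$ attached to the partitions $(v_p(k_1),\dots,v_p(k_n))$. Write $L(s,\pi)=\sum\lambda(a)a^{-s}$, so that $\lambda(a)=s_{(a,1,\dots,1)}$ for $q\nmid a$, and put
\[
N(V)=\sum_{a\ge1}\frac{\lambda(a)}{\sqrt a}V(a),\qquad V_\kappa(x)=V(x/\kappa).
\]
Let $\langle\,\cdot\,\rangle_q$ be the spectral average in the Kuznetsov formula of level $q$, and let $\langle\,\cdot\,\rangle$ be its Sato--Tate model. Both are defined in Section \ref{secnot}. For an archimedean test function $f$, the off-diagonal term is
\[
\cK_q(B,B')=\av{\hat f B\ol{B'}}_q-\av{\hat f B\ol{B'}}.
\]

\begin{theorem}\label{thm2}
Fix $f$ and $\eta>0$, and put $T=q^\eta$. Let $V,V^\flat$ be smooth functions on $(0,\infty)$ which vanish at the multiples of $q$ and on $[qT,\infty)$, and whose $j$-th derivatives are $O_j((T/x)^j)$ for $j\ge0$. Suppose that $V^\flat=0$ on $(0,1]$ and $V^\flat=V$ on $[T,\infty)$. For large $q$ there is an integer $D$ coprime to $q$ such that, whenever $|\bm|,|\bm'|\le qT^{-6}$,
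\[
\cK_q\big(N(V)s_\bm,N(V)s_{\bm'}\big)=\lim_{q'\to\infty}\cK_{q'}\big(N(V^\flat_{q'/q})s_\bm,N(V^\flat_{q'/q})s_{\bm'}\big)+O_A(q^{-A}).
\]
Here $q'$ runs over the primes congruent to $q$ modulo $D$, and $A$ is arbitrary.
\end{theorem}

The computation at the prime $q$ (Lemma \ref{leq}) is the $\Gamma_1(q)$ version of Blomer's evaluation. The Poisson summation in Section \ref{secthm2} has a counterpart in degree two in \cite{Zh}, where again only the zero frequencies and the balanced ranges survive. We remove the Eisenstein series by the device of Lindenstrauss and Venkatesh \cite{LV}.

\subsection{Notation}\label{secnot}
The letters $\ve$ and $A$ denote arbitrarily small and arbitrarily large positive constants. A quantity is \emph{negligible} if it is $O_A(q^{-A})$. Implied constants may depend on $n$ and on all fixed test functions and parameters. We write $\cL=\log q$ and $\widetilde V(s)=\int_0^\infty V(x)x^{s-1}dx$, and $\|\cdot\|$ is the norm of $L^2(0,\infty)$.

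Let $U\subset G$ be the upper triangular unipotent group. Let $\psi$ be the standard character of $\Q\backslash\A$, and put $\psi(x)=\psi(\sum x_{j,j+1})$ on $U(\A)$. Put $K_p=G(\Z_p)$ for $p\neq q$, and let $K_q\subset G(\Z_q)$ consist of the matrices with last row $\equiv(0,\dots,0,1)\pmod q$. All these groups have volume one. Let $K=O(n)\prod K_p$. A cuspidal representation with a $K$-fixed vector has conductor $1$ or $q$, and in the second case the vector is unique up to scalars \cite{JPSS}.

A \emph{test function} $f$ is smooth, compactly supported and bi-$O(n)$-invariant on $G(\R)/\R_{>0}$, and $\hat f(\mu)$ is its spherical transform. The transforms are exactly the symmetric Paley--Wiener functions \cite[Ch.~IV, Theorem 7.1]{He}. We normalize $W_\mu$ to be entire and symmetric in $\mu$; it is never the zero function. Fix a positive diagonal matrix $\by$. The Whittaker--Plancherel theorem (\cite[Ch.~15]{Wa}, \cite{GK}) gives
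\begin{equation}\label{eqWP}
\int_{U(\R)}f(\by^{-1}x\by)\psi(x)\,dx=\int_{\re\mu=0}\hat f(\mu)\,|W_\mu(\by)|^2\,d\nu(\mu),
\end{equation}
where $\nu$ is a fixed measure with an almost everywhere positive density.

In the spectral decomposition of the $K$-invariant functions \cite{MW}, give each normalized Hecke eigenfunction and each Eisenstein series $\varphi$ the weight
\[
\Big|\int_{U(\Q)\backslash U(\A)}\varphi(x\by)\ol{\psi(x)}\,dx\Big|^2 .
\]
This defines a positive measure $\fm_q$ on the spectrum, in which $\pi\in\cF(q)$ has mass $\omega_\pi|W_\mu(\by)|^2$. Let $\E$ denote expectation when the $\alpha_p$, for all primes $p$, are the eigenvalues of independent Haar-random unitary matrices. Let $\fm$ be the product of this probability measure with $|W_\mu(\by)|^2d\nu$. We put
\[
\av{\Phi}_q=\int\Phi\,d\fm_q,\qquad \av{\Phi}=\int\Phi\,d\fm .
\]

For cuspidal $\pi$ we have $\lambda(a)\ll a^{1/2}$ and $|\re\mu_j|\le\frac12-\frac1{n^2+1}$ by \cite{LRS}. For $\pi\in\cF(q)$ the $L$-function is entire, and \cite{GJ}
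\begin{equation}\label{eqFE}
L(\thalf+s,\pi)=\epsilon_\pi\, q^{-s}\cG_\mu(s)L(\thalf-s,\tilde\pi),\qquad
\cG_\mu(s)=\prod_{j=1}^n\frac{\Gamma_\R(\frac12-s-\mu_j)}{\Gamma_\R(\frac12+s+\mu_j)},
\end{equation}
where $|\epsilon_\pi|=1$ and $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$.

\section{The proof of Theorem \ref{thm1}}
We start from an exact orthogonality relation, proved in Section \ref{secK}. It is an unbalanced form of the observation behind \cite[Theorem 4]{Bl}.

\begin{lemma}\label{leorth}
For each $f$ there is $c_f>0$ such that $\cK_q(s_\bk,s_{\bk'})=0$ whenever $q\nmid|\bk||\bk'|$ and
\[
\max(|\bk|,|\bk'|)\min(|\bk|,|\bk'|)^{n-1}\le c_fq^n .
\]
\end{lemma}

We may assume that $2\in S$. Let $\cA$ be the algebra spanned by the functions $\hat f s_\bk\ol{s_{\bk'}}$, where $\bk,\bk'$ involve only primes of $S$. By the Stone--Weierstrass theorem, $\cA$ is dense in $C_0(\cX)$. On unitary parameters we have $\ol{s_\bk(\alpha)}=s_\bk(\alpha^{-1})$ and $|\alpha_{p,1}\cdots\alpha_{p,n}|=1$. Therefore every element of $\cA$ has the same modulus as a finite sum
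\begin{equation}\label{eqOmega}
\Omega=\sum_i\hat f_i\,s_{\bk_i}.
\end{equation}
Only the modulus will matter. Following the idea of \cite{LV}, put
\[
\Theta=\prod_{\substack{I,J\subset\{1,\dots,n\}\\ 0<|I|=|J|<n}}\Big(1-\prod_{i\in I}2^{\mu_i}\prod_{j\in J}\alpha_{2,j}\Big).
\]
The Paley--Wiener theorem shows that $\Theta\cA\subset\cA$. The zero set of $\Theta$ is $\fm$-null.

\begin{lemma}\label{leequi}
The function $\Theta$ vanishes on the non-cuspidal spectrum. If $\Omega\in\cA$, and $\Phi$ is a continuous function of $\mu$ and finitely many $\alpha_p$ with polynomial growth in $\mu$, then
\[
\lim_{q\to\infty}\av{|\Omega|^2\Phi}_q=\av{|\Omega|^2\Phi}.
\]
The part of the spectrum outside $\cF(q)$ contributes $o(1)$.
\end{lemma}
\begin{proof}
A non-cuspidal representation in the spectrum is a constituent of one induced from cuspidal representations $\sigma_1,\dots,\sigma_r$ with $r\ge2$. Every double coset of the Borel subgroup and $K_q$ contains a permutation matrix, so a non-zero $K_q$-fixed vector of the induced representation is non-zero at such a matrix. Now $K_q$ contains all diagonal unit matrices with last entry $1$. Hence all but at most one of the $\sigma_i$ have central character unramified at $q$. Such a character is unramified at every prime, so it equals $|\cdot|^s$ for some $s$. The archimedean parameters of this $\sigma_i$ have sum $s$, and its Satake parameters at $2$ have product $2^{-s}$. Thus $\Theta=0$.

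Enlarge $S$ so that $\Phi$ is a function on $\cX$. By Lemma \ref{leorth}, the finite measures $|\Omega|^2\fm_q$ and $|\Omega|^2\fm$ agree on any given element of $\cA+\mathbb C$ once $q$ is large. This proves the limit for bounded $\Phi$. The general case follows because $\cA$ is stable under multiplication by symmetric polynomials in $\mu$.

Finally, outside $\cF(q)$ either $\Theta=0$, or $\mu$ lies in the discrete set of parameters of cusp forms of level one. These conditions define a fixed closed $\fm$-null set, and weak convergence gives the last assertion.
\end{proof}

We now define the mollified value. Fix $0<\theta<1$ and a real $P\in C_c^\infty(\R)$ with $P(0)=1$ and $P(x)=0$ for $x\ge\theta$. Write $1/L(s,\pi)=\sum\lambda^-(m)m^{-s}$, and set
\[
M=\sum_{m\ge1}\frac{\lambda^-(m)}{\sqrt m}P\Big(\frac{\log m}{\cL}\Big).
\]
Each non-zero $\lambda^-(m)$ here is $\pm s_\bm$ for an index with $|\bm|=m$. Note also that $s_\bk s_{\bk'}$ is a sum of terms $s_{\mathbf l}$ with $|\mathbf l|=|\bk||\bk'|$.

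Let $\delta>0$ be sufficiently small in terms of $n$ and $\theta$, and put
\[
Y=q^{1-16n\delta},\qquad T=q^{17n\delta}.
\]
Choose a real smooth function $w$ with $w=1$ on $(-\infty,1+\delta]$ and $w=0$ on $[1+2\delta,\infty)$. Choose $\phi\in C_c^\infty(-\frac12,\frac12)$ with $\phi(0)=1$. Define
\[
V^0(x)=w\Big(\frac{\log x}{\cL}\Big),\qquad R(x)=V^0(x)\sum_{j\ge1}\phi\Big(\frac{x-jq}{Y}\Big),\qquad V=V^0-R,
\]
and
\[
X=N(V)M .
\]
The sum $N(V^0)$ approximates $L(\frac12,\pi)$. We subtract $R$ so that $V$ vanishes at the multiples of $q$. The first proposition shows that this does no harm.

\begin{proposition}\label{pro1}
The integral of $|X|^2$ against $\fm_q$, taken over those $\pi\in\cF(q)$ with $L(\frac12,\pi)=0$ and $\mu$ in a fixed compact set, is $O(q^{-\delta})$.
\end{proposition}

\begin{proposition}\label{pro2}
For $\Omega\in\cA$ and $j=0,1,2$, we have $\av{|\Omega|^2X^j}_q=\av{|\Omega|^2}+o(1)$.
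\end{proposition}
\begin{proof}
By \eqref{eqOmega}, $|\Omega|^2X^j$ is a combination of terms $\hat fs_\bk\ol{s_{\bk'}}$, where $f$ lies in a fixed finite set, $q\nmid|\bk|$, $|\bk'|\ll1$, and $|\bk|\ll q^{2(1+2\delta+\theta)}=o(q^4)$. Since $n\ge4$, Lemma \ref{leorth} lets us replace $\fm_q$ by $\fm$.

Say that a function has \emph{degree} $k$ if multiplying each $\alpha_p$ by a unit scalar $z_p$ multiplies it by $\prod z_p^{v_p(k)}$. Functions of different degrees are orthogonal under $\E$, so only the parts of $X^j$ of bounded degree contribute. The part of $X$ of a fixed degree $k$ tends uniformly to $k^{-1/2}\sum_{am=k}\lambda(a)\lambda^-(m)$. This is $1$ for $k=1$, and $0$ otherwise.
\end{proof}

\begin{proposition}\label{pro3}
For $\Omega\in\Theta\cA$, we have $\av{|\Omega X|^2}_q=(1+\|P'\|^2)\av{|\Omega|^2}+o(1)$.
\end{proposition}

Propositions \ref{pro1} and \ref{pro3} are established in Section \ref{secmom}. We first deduce the main theorem.

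\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{leequi}, the restriction of $\fm_q$ to $\cF(q)$, viewed on $\cX$, tends vaguely to $\fm$. Let $\fm^0\le\fm$ be any vague limit point of its further restriction to the forms with $L(\frac12,\pi)=0$.

Put $c=(1+\frac12\|P'\|^2)^{-1}$. We have $1\le(1-c\re X)^2+2c|X|$ and $2(\re X)^2=|X|^2+\re X^2$. The three propositions therefore give, for $\Omega\in\Theta\cA$,
\[
\int|\Omega|^2d\fm^0\le\lim_{q\to\infty}\av{|\Omega|^2(1-c\re X)^2}_q=(1-c)\int|\Omega|^2d\fm .
\]
The infimum of $\|P'\|^2$ is $1/\theta$, so the infimum of $1-c$ is $1/(1+2\theta)$. Letting $\theta\to1$, we may replace $1-c$ by $\frac13$.

Apply this inequality to $\Omega\Psi$, with $\Psi$ in the dense algebra $\cA$. We obtain $|\Omega|^2\fm^0\le\frac13|\Omega|^2\fm$ as measures. Thus $\fm^0\le\frac13\fm$ away from the zero set of $\Theta$, which is null for both measures.

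We have shown that, for every non-negative $h\in C_c(\cX)$,
\[
\sum_{\pi\in\cF(q)}h(\pi)|W_\mu(\by)|^2\omega_\pi\longrightarrow\int\E[h]\,|W_\mu(\by)|^2d\nu,
\]
and that the forms with $L(\frac12,\pi)=0$ contribute at most one third of this limit, up to $o(1)$. For each $\mu$ there is a $\by$ with $W_\mu(\by)\neq0$, so a partition of unity removes the factor $|W_\mu(\by)|^2$. Since $\int\E[h]\,d\nu>0$ by hypothesis, the theorem follows.
\end{proof}

\section{The mollified second moment}\label{secmom}
For $F\in C_c^\infty(0,\infty)$, define the dual sum
\[
N^*(F)=\sum_{b\ge1}\frac{\ol{\lambda(b)}}{\sqrt b}F^*_\mu(b),\qquad
F_\mu^*(x)=\frac1{2\pi i}\int_{(0)}\widetilde F(s)\cG_\mu(s)\Big(\frac xq\Big)^sds .
\]
By Mellin inversion and \eqref{eqFE}, for every prime $q'$ we have
\begin{equation}\label{eqdual}
|N(F_{q'/q})|=|N^*(F)|\qquad\text{on }\cF(q').
\end{equation}
The weight $F^*_\mu$ does not depend on $q'$.

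Put $\sigma_0=1/(4n^2)$, and let $\mathcal D$ be the set of $\mu$ with $\sum\mu_j=0$ and $|\re\mu_j|<\frac12-2\sigma_0$. It contains a neighbourhood of fixed width of all cuspidal parameters. For $\mu\in\mathcal D$ and $-A\le\sigma\le\sigma_0$, Stirling's formula bounds the $j$-th factor of $\cG_\mu(\sigma+it)$ by $O((1+|it+\mu_j|)^{-\sigma-\re\mu_j})$. Hence
\begin{equation}\label{eqStir}
\cG_\mu(\sigma+it)\ll(1+|\mu|)^{O(1)}(1+|t|)^{-n\sigma}.
\end{equation}
In particular $F_\mu^*(x)$ is holomorphic in $\mu\in\mathcal D$. It decays rapidly in $x$, with polynomial dependence on $\mu$.

The next two lemmas dispose of the correction $R$.

\begin{lemma}\label{leR}
For $\mu\in\mathcal D$ and $A\ge2$ we have, with implied constants polynomial in $|\mu|$,
\[
R_\mu^*(x)\ll\Big(\frac{T^n}{x}\Big)^A,\qquad\sum_{b\ge1}\frac{|R_\mu^*(b)|^2}{b}\ll q^{-4\delta}.
\]
\end{lemma}
\begin{proof}
Let $F$ be the $j$-th summand of $R$, so that $j\le2q^{2\delta}$, and put $T_j=jq/Y\le T$. Then
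\[
\widetilde F(\sigma+it)\ll(jq)^\sigma T_j^{-1}(1+|t|/T_j)^{-B}
\]
for every $B$. Moving the contour to $\re s=-A$ gives $F^*_\mu(x)\ll(T^n/jx)^A$, and summing over $j$ proves the first bound.

For $\sigma\in\{0,\sigma_0\}$ and $i\in\{0,1\}$, Plancherel's theorem and \eqref{eqStir} give
\[
\int_0^\infty\big|(x\partial_x)^iF_\mu^*(x)\big|^2\frac{dx}{x^{1+2\sigma}}\ll j^{2\sigma}T_j^{2i-1-2n\sigma}.
\]
We compare the sum with an integral, use $x^{-2}\le x^{-1-2\sigma_0}$ for $x\ge1$, and apply the Cauchy--Schwarz inequality:
\[
\sum_b\frac{|F^*_\mu(b)|^2}b\ll\int_1^\infty|F^*_\mu|^2\frac{dx}x+\int_1^\infty|F^*_\mu|\,|x\partial_xF^*_\mu|\frac{dx}{x^2}
\ll T_j^{-1}+j^{2\sigma_0}T_j^{-2n\sigma_0}\ll q^{-8\delta}.
\]
The triangle inequality over $j$ gives the second bound.
\end{proof}

\begin{lemma}\label{lemodel}
Let $\tau_q(a)$ be the number of divisors of $a$ not exceeding $q$. For any complex numbers $z_a$,
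\[
\E\Big|\sum_az_a\lambda(a)M\Big|^2\ll q^\ve\sum_a\tau_q(a)|z_a|^2 .
\]
\end{lemma}
\begin{proof}
The product $\lambda(a)\lambda^-(m)$ has degree $am$, and at most $\tau_q(am)\ll q^\ve\tau_q(a)$ of the products share this degree. Also $\E|\lambda(a)|^2=1$, and $\lambda^-(m)\ll m^\ve$ on tempered parameters. Use orthogonality between degrees and the Cauchy--Schwarz inequality within each degree.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro1}]
The Mellin transform of $V^0$ has a single pole, at $s=0$, with residue $1$. On $\re s=-A$ it is $O(q^{-A(1+\delta)})$ times a rapidly decreasing function. By \eqref{eqFE}, the difference $N(V^0)-L(\frac12,\pi)$ is negligible. If $L(\frac12,\pi)=0$, then \eqref{eqdual} and Lemma \ref{leR} show that, up to a negligible error,
\[
|X|=\Big|\sum_{b\le T^{n+1}}\frac{\ol{\lambda(b)}}{\sqrt b}R^*_\mu(b)\Big|\,|M| .
\]
The weight is holomorphic in $\mu$. The mean value inequality therefore gives, for a fixed compact set $\mathcal B\subset\mathcal D$,
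\[
|X|^2\ll\int_{\mathcal B}\Big|\sum_{b\le T^{n+1}}\frac{\lambda(b)}{\sqrt b}\ol{R^*_{\mu'}(b)}\,M\Big|^2d\mu'+q^{-A}.
\]
Choose $f$ with $|\hat f|\ge1$ on the given compact set, and integrate the right side against $|\hat f|^2\fm_q$ over the whole spectrum. Since $T^{n+1}q^\theta=o(q)$, Lemma \ref{leorth} replaces $\fm_q$ by $\fm$. Lemmas \ref{leR} and \ref{lemodel} finish the proof.
\end{proof}

Choose a real smooth function $w_1$ with $w_1=0$ on $(-\infty,\delta]$ and $w_1=w$ on $[2\delta,\infty)$. Put
\[
w_2(x)=w_1(1-x),\qquad V^1(x)=w_1\Big(\frac{\log x}\cL\Big),\qquad V^\flat=V^1-R,
\]
and
\[
Q(v)=\thalf v(0)^2+\|v\|^2\|P'\|^2+\|v'\|^2\|P\|^2 .
\]
We compute three averages in the model by the method used for smooth sieve weights in \cite[Appendix D]{GT}.

\begin{lemma}\label{lemain}
Let $\Omega\in\cA$. As $q\to\infty$,
\begin{align}
\av{|\Omega N(V^0)M|^2}&=Q(w)\av{|\Omega|^2}+o(1),\label{eqD}\\
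\av{|\Omega N^*(V^1)M|^2}&=Q(w_2)\av{|\Omega|^2}+o(1),\label{eqD*}\\
\lim_{\kappa\to\infty}\av{|\Omega N(V^1_\kappa)M|^2}&=Q(w_1)\av{|\Omega|^2}+o(1).\label{eqD0}
\end{align}
\end{lemma}
\begin{proof}
For $u,u',z,z'$ with positive real parts, let
\[
Z(u,u',z,z')=\sum_{a,a',m,m'}\frac{\E\big[|\Omega|^2\lambda(a)\lambda^-(m)\ol{\lambda(a')\lambda^-(m')}\big]}{a^{\frac12+u}\,a'^{\frac12+u'}\,m^{\frac12+z}\,m'^{\frac12+z'}} .
\]
For real parts at least $-\frac18$, the Euler factor at $p\notin S$ is
\[
1+p^{-1}(p^{-u}-p^{-z})(p^{-u'}-p^{-z'})+O(p^{-3/2}).
\]
Consequently
\[
Z=\mathcal E\cdot\frac{\zeta(1+u+u')\zeta(1+z+z')}{\zeta(1+u+z')\zeta(1+u'+z)},
\]
where $\mathcal E$ is holomorphic in that region and is bounded there by a rapidly decreasing function of $\mu$. At the origin the local factors of $L$ and $1/L$ cancel, so $\mathcal E(0)=\E|\Omega|^2$.

Let $v\in C_c^\infty(\R)$ be real. Put $\check v(u)=\int v(x)e^{ux}dx$ and $F(x)=v(\log x/\cL)$. Then
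\begin{equation}\label{eqfour}
\E|\Omega N(F)M|^2=\frac1{(2\pi i)^4}\int\check v(u)\check v(u')\check P(z)\check P(z')\,Z\Big(\frac u\cL,\frac{u'}\cL,\frac z\cL,\frac{z'}\cL\Big)\,du\,du'\,dz\,dz',
\end{equation}
taken over $\re u=\re u'=1$ and $\re z=\re z'=3$. On these lines the last factor is polynomially bounded, uniformly in $q$, and it tends to $\E|\Omega|^2$ times
\[
\frac{(u+z')(u'+z)}{(u+u')(z+z')}=1+(u-z)(u'-z')\int_0^\infty\!\!\int_0^\infty e^{-(u+u')x-(z+z')y}\,dx\,dy .
\]
By dominated convergence, $\av{|\Omega N(F)M|^2}$ tends to $\av{|\Omega|^2}$ times
\[
v(0)^2+\int_0^\infty\!\!\int_0^\infty\big(v(x)P'(y)-v'(x)P(y)\big)^2dx\,dy=Q(v).
\]
Taking $v=w$ on $[0,\infty)$ gives \eqref{eqD}.

For \eqref{eqD*}, we may replace $N^*(V^1)$ by its complex conjugate. This leads to \eqref{eqfour} with $v=w_2$ and the extra factor $\cG_{-\mu}(-u/\cL)\cG_\mu(-u'/\cL)$. For $\re\mu=0$ this factor is polynomially bounded and tends to $1$, so the same argument applies.

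For \eqref{eqD0}, write $\kappa=q^r$ with $r\ge0$, and let $I_q(r)$ be the average in question. It comes from \eqref{eqfour} with $v=w_1$ and the extra factor $e^{r(u+u')}$. Move the $u$-contour to $\re u=-2$. The only pole crossed is at $u=-u'$, and its residue does not depend on $r$. Hence $I_q(r)=I_q(\infty)+O(e^{-r})$, uniformly in $q$. For fixed $r$ we have $I_q(r)\to Q(w_1)\av{|\Omega|^2}$, since translating $w_1$ to the right does not change $Q$. This proves \eqref{eqD0}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro3}]
Take $\Omega$ in the form \eqref{eqOmega}. Then $\Omega M$ is a combination of terms $\hat f_is_\bm$ with $|\bm|\ll q^\theta$ and polynomially bounded coefficients. Since $\delta$ is small, Theorem \ref{thm2} applies to $V$ and $V^\flat$ with $\eta=17n\delta$. With $\kappa=q'/q$, it gives
\begin{multline}\label{eqtransfer}
\av{|\Omega X|^2}_q=\av{|\Omega N(V)M|^2}\\
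+\lim_{q'\to\infty}\Big(\av{|\Omega N(V^\flat_\kappa)M|^2}_{q'}-\av{|\Omega N(V^\flat_\kappa)M|^2}\Big)+o(1).
\end{multline}
In the limit, $q$ and $M$ are fixed.

Consider the average at level $q'$. The non-cuspidal spectrum contributes nothing, because $\Theta$ vanishes there. For cusp forms of level one, Mellin inversion and the convexity bound give $N(V^\flat_\kappa)\ll_q(1+|\mu|)^{O(1)}$, uniformly in $\kappa$. By Lemma \ref{leequi}, their contribution tends to zero. On $\cF(q')$ we use \eqref{eqdual}. The terms $b>B$ of $N^*(V^\flat)$ contribute $O_q(B^{-1}(1+|\mu|)^{O(1)})$, and the remaining terms form a continuous function of $\mu$ and finitely many $\alpha_p$. Thus Lemma \ref{leequi} yields
\[
\lim_{q'\to\infty}\av{|\Omega N(V^\flat_\kappa)M|^2}_{q'}=\av{|\Omega N^*(V^\flat)M|^2}.
\]

It remains to remove $R$. Both $\sum|R(a)|^2/a$ and $\int|R(x)|^2dx/x$ are $O(\cL Y/q)$, and $\tau_q$ is periodic with mean $O(\cL)$. Lemmas \ref{leR} and \ref{lemodel} therefore give
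\[
\av{|\Omega N(R)M|^2}+\av{|\Omega N^*(R)M|^2}+\limsup_{\kappa\to\infty}\av{|\Omega N(R_\kappa)M|^2}\ll q^{-\delta}.
\]
By the triangle inequality and Lemma \ref{lemain}, equation \eqref{eqtransfer} becomes
\[
\av{|\Omega X|^2}_q=\big(Q(w)+Q(w_2)-Q(w_1)\big)\av{|\Omega|^2}+o(1).
\]
We have $w(0)=w_2(0)=1$ and $w_1(0)=0$. Since $w_1=w$ on $[1,\infty)$,
\[
\|w\|^2+\|w_2\|^2-\|w_1\|^2=\int_0^1w^2=1,\qquad \|w'\|^2+\|w_2'\|^2-\|w_1'\|^2=\int_0^1w'^2=0 .
\]
Hence $Q(w)+Q(w_2)-Q(w_1)=1+\|P'\|^2$.
\end{proof}

\section{Initial treatment of $\cK_q$}\label{secK}
We turn to Lemma \ref{leorth} and Theorem \ref{thm2}. Let $\bk,\bk'$ be indices with $q\nmid|\bk||\bk'|$, and put
\[
d=\diag(\bk),\qquad d'=\diag(\bk'),\qquad\rho=\frac{|\bk|}{|\bk'|},\qquad\Delta(\bk)=\prod_{j=1}^nk_j^{(n+1-2j)/2}.
\]
By Shintani's formula \cite{Sh}, translation by $d$ at the primes $p\ne q$ multiplies the Whittaker value at $\by$ by $\Delta(\bk)^{-1}s_\bk$. We take Whittaker coefficients, in both variables, of the automorphic kernel of $f\otimes\bigotimes_p\mathbf 1_{K_p}$. This gives the Kuznetsov formula
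\begin{equation}\label{eqKuz}
\av{\hat fs_\bk\ol{s_{\bk'}}}_q=\Delta(\bk)\Delta(\bk')\sum_\gamma\prod_vO_v(\gamma),\qquad
O_v(\gamma)=\int F_v(x\gamma x')\psi_v(x)\psi_v(x')\,dx\,dx' .
\end{equation}
The integral is over $(U\times U)(\Q_v)$ modulo the stabilizer of $\gamma$, and
\[
F_\infty(g)=f(\by^{-1}g\by),\qquad F_q=\mathbf 1_{K_q},\qquad F_p=\mathbf 1_{dK_pd'^{-1}}\quad(p\ne q).
\]
The sum is over the rational monomial matrices for which the character is trivial on the stabilizer. These are the block anti-diagonal matrices with scalar blocks; see \cite{Fr} or \cite[Section 4]{Bl}. We say that $\gamma$ \emph{occurs} if its term is non-zero. The finite places then force $|\det\gamma|=\rho$.

A scalar $r$ occurs only if $\bk=|r|\bk'$ and $r\equiv1\pmod q$. If $|\bk|,|\bk'|<(q/2)^n$, the numerator and denominator of $r$ are less than $q/2$ in modulus, so $r=1$. For $\bk=\bk'$, the finite places contribute $\Delta(\bk)^{-2}$ to the identity term. By \eqref{eqWP} and the orthonormality of Schur polynomials, the identity term is $\av{\hat fs_\bk\ol{s_{\bk'}}}$. In this range, therefore, $\cK_q(s_\bk,s_{\bk'})$ is the contribution of the non-scalar $\gamma$.

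\begin{lemma}\label{leminor}
Suppose that a non-scalar $\gamma$ occurs, and let $C_j$ be the product of the non-zero entries in its last $j$ rows. For $1\le j\le n-1$, the number $C_j|\bk'|$ is a non-zero integer multiple of $q$, and
\[
C_j|\bk'|\ll|\bk|^{j/n}|\bk'|^{1-j/n}.
\]
\end{lemma}
\begin{proof}
Consider the minor of $g=x\gamma x'$ formed from the last $j$ rows and from the columns that $\gamma$ occupies in those rows. It equals $\pm C_j$. The support of $F_p$ gives $C_j|\bk'|\in\Z_p$ for $p\ne q$. On the support of $F_\infty$ the entries of $g$ are $O(\rho^{1/n})$, which gives the size bound.

Let the top block of $\gamma$ have size $t<n$. For $j\le n-t$ the minor avoids the last column, so $g\in K_q$ implies $v_q(C_j)\ge1$. For $n-t\le j\le n$ the valuation $v_q(C_j)$ is an affine function of $j$ which vanishes at $j=n$. It is therefore positive for all $j<n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{leorth}]
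If $c_f$ is small, Lemma \ref{leminor} with $j=1$ or $j=n-1$ shows that no non-scalar $\gamma$ occurs.
\end{proof}

Now suppose that $|\bk|$ and $|\bk'|$ are at most a sufficiently small multiple of $q^2$. Lemma \ref{leminor} gives $v_q(C_j)=1$ for $1\le j\le n-1$. From top to bottom, the entries of $\gamma$ then have valuations $-1,0,\dots,0,1$. As the blocks are scalar,
\begin{equation}\label{eqshape}
\gamma=\begin{pmatrix}&&E\\&\gamma'&\\C&&\end{pmatrix},\qquad v_q(C)=1,\quad v_q(E)=-1,
\end{equation}
where $\gamma'\in\GL_{n-2}(\Z_q)$ is again block anti-diagonal with scalar blocks.

\section{Some local Kloosterman integrals}
Let $H\subset U$ be the Heisenberg group of matrices
\[
\xi=\begin{pmatrix}1&u&u_0\\&I_{n-2}&v\\&&1\end{pmatrix},
\]
where $u$ is a row and $v$ is a column. Thus $\psi(\xi)=\psi(u_1+v_{n-2})$. The group $U$ is the semidirect product of $H$ and the middle unipotent group $U_{n-2}$, and the stabilizer of \eqref{eqshape} lies in $U_{n-2}\times U_{n-2}$. Write $x=\xi x_1$ and $x'=x_1'\xi'$ with $x_1,x_1'\in U_{n-2}$, and put $B=x_1\gamma'x_1'$. Then
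\begin{equation}\label{eqg}
g=x\gamma x'=\begin{pmatrix}
Cu_0&uB+Cu_0u'&E+uBv'+Cu_0u_0'\\
Cv&B+Cvu'&Bv'+Cu_0'v\\
C&Cu'&Cu_0'
\end{pmatrix}.
\end{equation}
The last row of $g$ begins with $C(1,u_1')$, and the last row of $g^{-1}$ begins with $E^{-1}(1,-u_1)$.

\begin{lemma}\label{leq}
Let $\gamma$ be as in \eqref{eqshape}. If $\gamma'=rI_{n-2}$ with $r\equiv1\pmod q$, then $O_q(\gamma)=q^{n-2}$. Otherwise $O_q(\gamma)=0$.
\end{lemma}
\begin{proof}
By \eqref{eqg}, we have $g\in K_q$ exactly when
\begin{gather*}
B\in\GL_{n-2}(\Z_q),\qquad u,u'\in\Z_q^{n-2},\qquad u_0'\in C^{-1}+\Z_q,\\
v\in q^{-1}\Z_q^{n-2},\qquad v'\in-B^{-1}v+\Z_q^{n-2},
\end{gather*}
and $u_0$ lies in the coset of $\Z_q$ that makes the upper right entry integral. This coset is contained in $q^{-1}\Z_q$. For fixed $B\in\GL_{n-2}(\Z_q)$, the integral over $\xi,\xi'$ is therefore
\[
\int_{q^{-1}\Z_q^{n-2}}\psi_q\big(((I-B^{-1})v)_{n-2}\big)\,dv .
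\]
This equals $q^{n-2}$ if the last row of $B$ is congruent to $(0,\dots,0,1)$ modulo $q$, and it vanishes otherwise.

The first non-zero entry in the last row of $B$ is the entry of $\gamma'$ in that row, which is a unit. If the integral is non-zero, this entry lies on the diagonal and is $\equiv1\pmod q$. So $\gamma'$ is a single block $rI_{n-2}$ with $r\equiv1$. In that case $B/r$ ranges over $U_{n-2}(\Z_q)$, which has volume one and on which $\psi_q$ is trivial.
\end{proof}

In our range $r=C_2/C_1$ is a quotient of two integers of modulus less than $q/2$, by Lemma \ref{leminor}. Thus $r=1$. We parametrize the corner entries by
\begin{equation}\label{eqCE}
E=\frac{k_1}{k_n'\,qc},\qquad C=\frac{k_n\,qc'}{k_1'},\qquad\Big|\frac{c'}c\Big|=\prod_{j=2}^{n-1}\frac{k_j}{k_j'},
\end{equation}
where the last condition says that $|CE|=\rho$. The matrix $\gamma^\circ=d^{-1}\gamma d'$ has corner entries $1/(qc)$ and $qc'$, and middle entries $k_j'/k_j$. Once $c,c'$ are fixed, it does not depend on $k_1$ or $k_1'$. Define
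\[
\mathrm{Kl}=\prod_{p\ne q}\int_{(U\times H)(\Q_p)}\mathbf 1_{K_p}(x\gamma^\circ x')\,\psi_p(dxd^{-1})\,\psi_p(d'x'd'^{-1}),
\]
and write $\cJ(C,E)=O_\infty(\gamma)$. We conjugate the variables in $O_p$ by $d$ and $d'$. The product of the Jacobians is $\Delta(\bk)^{-2}(k_n'/k_1')^{n-1}$, so
\begin{equation}\label{eqK}
\cK_q(s_\bk,s_{\bk'})=q^{n-2}\frac{\Delta(\bk')}{\Delta(\bk)}\Big(\frac{k_n'}{k_1'}\Big)^{n-1}\sum_{c,c'}\mathrm{Kl}\cdot\cJ(C,E).
\end{equation}
The last rows of $x\gamma^\circ x'$ and of its inverse show that $c$ and $c'$ are integers, and they are coprime to $q$ by \eqref{eqshape}.

We need only the following soft properties of $\mathrm{Kl}$.

\begin{lemma}\label{lefin}
Fix non-zero integers $c,c'$ and the entries $k_j,k_j'$ with $j\ge2$, all less than $q$ in modulus and satisfying the last condition in \eqref{eqCE}. Regard $\mathrm{Kl}$ as a function of the positive integers $k_1/k_2$ and $k_1'/k_2'$. It has periods $|c|$ and $|c'|$ in these variables, and it is $O(q^{O(1)})$. It is unchanged if $q$ is replaced by a larger prime congruent to $q$ modulo a sufficiently high power of $(q-1)!$.
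\end{lemma}
\begin{proof}
On the domain of integration we have $cx_{12},\,c'x_{12}'\in\Z_p$, again by the last rows of the matrix and its inverse. This gives the periodicity.

Put $\Pi=cc'\prod_{j\ge2}k_jk_j'$. Solving \eqref{eqg}, with $\gamma^\circ$ in place of $\gamma$, shows that all coordinates lie in $\Pi^{-O(1)}\Z_p$. It also shows that the local factor is $1$ when $p\nmid\Pi$. This gives the bound.

If $p\mid\Pi$, then $p<q$. Conjugating $x$ by $\diag(q^{-1},1,\dots,1,q)\in K_p$ removes $q$ from $\gamma^\circ$, and it divides $x_{12}$ and $x_{n-1,n}$ by $q$ in the character. The new domain is compact and independent of $q$, $k_1$ and $k_1'$. The local factor therefore depends on $q$ only modulo a power of $p$.
\end{proof}

The integral $\cJ(C,E)$ is defined for all non-zero real $C,E$. Put
\[
\rho=|CE|,\qquad\Lambda=|E|\rho^{-1/n},\qquad\Lambda'=|C|^{-1}\rho^{1/n}.
\]

\begin{lemma}\label{learch}
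Suppose that $|C|^{\pm1},|E|^{\pm1}\le q^{O(1)}$. Then $\cJ(C,E)=0$ unless $\Lambda,\Lambda'\gg1$, and
\[
(E\partial_E)^i(C\partial_C)^j\cJ(C,E)\ll_{i,j}q^{O(1)}\Lambda^i\Lambda'^j .
\]
If $\Psi$ is supported in a dyadic range and $x^j\Psi^{(j)}(x)\ll_jT^j$ for $j\ge0$, then
\[
\int\Psi(E)\cJ(C,E)\,dE\ll_Aq^{O(1)}\Big(\frac T{\rho^{1/n}}\Big)^A,\qquad
\int\Psi(C)\cJ(C,E)\,dC\ll_Aq^{O(1)}\big(T\rho^{1/n}\big)^A .
\]
Here $\rho$ is the size of $|CE|$ on the support, and the exponents $O(1)$ are independent of $i$, $j$ and $A$.
\end{lemma}
\begin{proof}
On the support of $F_\infty$, the entries of $g$ are $O(\rho^{1/n})$ and those of $g^{-1}$ are $O(\rho^{-1/n})$. The two last rows give
\[
1+|u_1|\ll\Lambda,\qquad1+|u_1'|\ll\Lambda' .
\]
By \eqref{eqg}, where $B$ is now upper unipotent, all coordinates are $O(q^{O(1)})$.

Dilating $E$ by $t$ multiplies $\gamma$ on the left by $\diag(t,1,\dots,1)$. Conjugate $x$ by this matrix. The parameter $t$ then appears only in a Jacobian, in a left translate of $F_\infty$, and in the phase $\psi_\infty(tu_1)$. Each derivative at $t=1$ thus costs $O(\Lambda)$. In the same way, each derivative $C\partial_C$ costs $O(\Lambda')$.

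In the integral over $E$, we replace the variables $(E,v')$ by $g_{1,n},\dots,g_{n-1,n}$. By \eqref{eqg} the Jacobian is one, and the other entries of $g$ do not involve these variables. Moreover
\[
v'_{n-2}=g_{n-1,n}-Cu_0'v_{n-2},\qquad E=-\det g/C .
\]
As a function of $g_{n-1,n}$, the integrand is therefore a unimodular constant times
\[
\Psi(-\det g/C)\,F_\infty(g)\,\psi_\infty(g_{n-1,n}).
\]
Each derivative of $F_\infty$ saves $\rho^{-1/n}$, by homogeneity. The determinant is an affine function of $g_{n-1,n}$ with slope $O(\rho^{1-1/n})$, so each derivative of the first factor costs $O(T\rho^{-1/n})$. Repeated integration by parts proves the first integral bound.

The second follows from the first by inverting $g$. This replaces $(C,E)$ by $(1/E,1/C)$, replaces $f(g)$ by $\ol{f(g^{-1})}$, and conjugates $\cJ$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{secthm2}
\subsection{Isolating a smooth variable}
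By Pieri's rule, $\lambda(a)s_\bm$ is the sum of the $s_\bk$ with $m_j\mid k_j$, $k_{j+1}\mid m_j$ and $|\bk|=a|\bm|$. Hence
\[
N(V)s_\bm=\sum_{\substack{k_2,\dots,k_n\\m_j\mid k_j\mid m_{j-1}}}\ \sum_{\ell\ge1}\frac{V(r\ell)}{\sqrt{r\ell}}\,s_{(\ell m_1,k_2,\dots,k_n)},\qquad r=\prod_{j\ge2}\frac{k_j}{m_j}.
\]
We expand $N(V)s_{\bm'}$ likewise. All indices with a non-zero coefficient are coprime to $q$, because $V$ vanishes at the multiples of $q$. They satisfy $|\bk|,|\bk'|\le q^2T^{-5}$, so \eqref{eqK} applies.

By \eqref{eqCE},
\begin{equation}\label{eqcond}
|c|\Lambda\le\frac{\ell m_1}{q}\rho^{-1/n}\le\frac{\ell}{T^6}\rho^{-1/n},\qquad
|c'|\Lambda'\le\frac{\ell'm_1'}{q}\rho^{1/n}\le\frac{\ell'}{T^6}\rho^{1/n}.
\end{equation}
The middle expressions are at most $\max(|\bk|,|\bk'|)/q$. Since $\Lambda,\Lambda'\gg1$, the support of $\cJ$ restricts $c,c'$ to $|c|,|c'|<q$, even when $\ell,\ell'$ are real. In particular their coprimality to $q$ is automatic.

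Fix $c,c'$ and the $k_j,k_j'$ with $j\ge2$. There are at most $q^{O(1)}$ choices. Each choice contributes
\begin{equation}\label{eqsum}
\beta\,q^{n-2}\sum_{\ell,\ell'\ge1}\mathrm{Kl}(\ell,\ell')\Phi(\ell,\ell'),
\end{equation}
where $\beta\le q^{O(1)}$ depends only on $\bm,\bm'$ and the fixed entries, and
\[
\Phi(\ell,\ell')=\frac{V(r\ell)\ol{V(r'\ell')}}{(\ell\ell')^{n/2}}\,
\cJ\Big(\frac{k_nqc'}{\ell'm_1'},\frac{\ell m_1}{k_n'qc}\Big).
\]
Since $k_2\mid m_1$ and $k_2'\mid m_1'$, Lemma \ref{lefin} shows that $\mathrm{Kl}$ has period $|c|$ in $\ell$ and period $|c'|$ in $\ell'$. Let $\mathrm{Kl}_0$ be its mean value, and define $\Phi^\flat$ with $V^\flat$ in place of $V$. We shall compare both sides of the theorem with
\begin{equation}\label{eqint}
\beta\,q^{n-2}\,\mathrm{Kl}_0\int_0^\infty\!\!\int_0^\infty\Phi^\flat(\ell,\ell')\,d\ell\,d\ell' .
\end{equation}

\subsection{The sum at level $q$}
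Insert smooth dyadic partitions $\ell\asymp L$, $\ell'\asymp L'$ into \eqref{eqsum} and \eqref{eqint}. There are $O(\cL^2)$ pieces, and on each of them $\rho,\Lambda,\Lambda'$ have a fixed order of magnitude. By Lemma \ref{learch}, a derivative in $\ell$ costs $O(T\Lambda/L)$ and a derivative in $\ell'$ costs $O(T\Lambda'/L')$.

Suppose first that $\rho^{1/n}\gg T^2$. Then \eqref{eqcond} gives $|c|T\Lambda/L\ll T^{-7}$. When we apply Poisson summation in $\ell$ modulo $c$, the non-zero frequencies are therefore negligible. The zero frequency is an integral over $E$, which is negligible by Lemma \ref{learch}. For the same reason, the corresponding piece of \eqref{eqint} is negligible. The case $\rho^{1/n}\ll T^{-2}$ is treated in the same way, using $\ell'$ and the integral over $C$.

In the remaining case $T^{-2}\ll\rho^{1/n}\ll T^2$, the bounds \eqref{eqcond} give
\[
|c|\Lambda\ll LT^{-4},\qquad|c'|\Lambda'\ll L'T^{-4}.
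\]
The piece vanishes unless $L,L'\gg T^4$, and then $\Phi=\Phi^\flat$ on it. We apply Poisson summation in both variables. Each integration by parts saves $T^{-3}$, so the non-zero frequencies are negligible. The zero frequency is the corresponding piece of \eqref{eqint}.

Thus \eqref{eqsum} and \eqref{eqint} differ by a negligible amount.

\subsection{The sum at level $q'$}
Let $D$ be a power of $(q-1)!$ so high that Lemma \ref{lefin} applies to all the finitely many choices above. Let $q'>q$ be a prime with $q'\equiv q\pmod D$; there are infinitely many, by Dirichlet's theorem. Put $\kappa=q'/q$.

The function $V^\flat_\kappa$ vanishes at the multiples of $q'$, and the indices now satisfy $|\bk|,|\bk'|\le q'qT^{-5}$. So \eqref{eqK} applies at level $q'$. The factor $\beta$ is unchanged, and by Lemma \ref{lefin} so is the periodic function $\mathrm{Kl}$. The factor $q^{n-2}$ is multiplied by $\kappa^{n-2}$, and the weight becomes $\kappa^{-n}\Phi^\flat(\ell/\kappa,\ell'/\kappa)$. In particular the range of $c,c'$ is the same as before. The analogue of \eqref{eqsum} is
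\[
\beta\,q^{n-2}\,\frac1{\kappa^2}\sum_{\ell,\ell'\ge1}\mathrm{Kl}(\ell,\ell')\,\Phi^\flat\Big(\frac\ell\kappa,\frac{\ell'}\kappa\Big).
\]
The function $\Phi^\flat$ is smooth and compactly supported in $(0,\infty)^2$. As $q'\to\infty$, these Riemann sums tend to \eqref{eqint}. Summing over $c,c'$ and the $k_j,k_j'$ proves Theorem \ref{thm2}.\qed

\end{document}
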